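\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\Pb}{\mathbb P_b(N+1)}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bH}{\overline H}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Regularity of planar GMM]{Regularity of minimizing movements for planar partitions}
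\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a structure theorem for the generalized minimizing movements of bounded partitions of the plane, with any number of phases and any initial datum of finite perimeter. Outside a closed set of times of dimension at most $1/2$, every such movement is carried by a strong solution of the network flow. On each complementary interval the time-discrete partitions have one finite combinatorial type and converge in $C^1$. Nothing is assumed about multiplicities. The main tool is an $\eps$-regularity theorem for the scheme, which excludes topological changes wherever the energy drop is small on the parabolic scale. For generic constant driving forces, however small, we deduce that the perimeters converge and that every generalized minimizing movement is a distributional solution.
\end{abstract}

\maketitle

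\section{Introduction}

The motion of a partition by the curvature of its interfaces is the basic model of grain growth. In the plane one expects to see a finite network of curves with $120^\circ$ junctions, whose combinatorial type changes only at exceptional instants. Such networks have been studied by PDE methods in \cite{MNT,INS,GMP}; see the survey \cite{MNPS}. These methods require an initial network with finitely many curves. Rough data call for weak solutions, such as the Brakke flows of \cite{Br,KT17,ST24}, the limits of thresholding \cite{LO}, and minimizing movements.

Little is known about the regularity of these weak solutions. The $\eps$-regularity theorems for Brakke flows apply near a plane \cite{Br} or a triple junction \cite{TW,ST25} of multiplicity one. Weak-strong uniqueness \cite{FHLS} applies to regular data until the first topological change. For general data, Kim and Tonegawa \cite{KT20} proved that almost every time slice of their planar Brakke flow consists locally of finitely many $W^{2,2}$ curves meeting at angles of $0$, $60$ or $120$ degrees. This is the closest result to ours. It concerns individual slices, and does not provide an interval of times on which the junctions persist.

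Minimizing movements for mean curvature flow originate in \cite{ATW,LS}, and were considered for partitions in \cite{DG,Car}. Bellettini and Kholmatov \cite{BK} proved their existence for bounded partitions, and H\"older continuity with exponent $1/2$ was obtained in \cite{BCK}. The identification of the limit as a distributional solution in \cite{LS}, like that in \cite{LO}, assumes that no perimeter is lost. For two phases and dimension at most seven, De Gennaro and Stuvard \cite{DGS} have recently shown without this assumption that the varifold limits are Brakke flows. Here we study the regularity of the movement in the plane, for any number of phases.

Let $\Pb$ be the family of partitions $\cA=(A_1,\dots,A_{N+1})$ of $\R^2$ into sets of finite perimeter, with $A_1,\dots,A_N$ bounded. We allow constant driving forces $H_1,\dots,H_N\ge0$, $H_{N+1}=0$, and set
$$
\Per(\cA):=\frac12\sum_{i=1}^{N+1}P(A_i),\qquad E(\cA):=\Per(\cA)+\sum_{i=1}^NH_i|A_i|.
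$$
Motion by curvature is the case $H=0$.

\begin{definition}[\bf Generalized minimizing movement]\label{def:GMM}
A discrete flow with time step $h>0$ starting from $\cG\in\Pb$ is a sequence $\{\cA^k\}$ such that $\cA^0=\cG$ and, for $k\ge1$, $\cA^k$ minimizes in $\Pb$ the functional
$$
\cA\mapsto E(\cA)+\frac1{2h}\sum_{i=1}^{N+1}\int_{A_i\Delta A_i^{k-1}}\dist(x,\p A_i^{k-1})\,dx .
$$
A map $\cM:[0,\infty)\to\Pb$ is a generalized minimizing movement (GMM) if there are discrete flows such that, along a sequence $h\to0$, $\cA^{[t/h]}\to\cM(t)$ in $L^1$ for every $t\ge0$.
\end{definition}

By \cite[Theorems 4.9 and 5.1]{BK}, a GMM exists for every $\cG$, and all interfaces stay in a fixed ball.

A \emph{labelled graph} is a finite graph with vertices of degree three, possibly together with finitely many circles, which also count as edges. Each edge is oriented and is labelled by two different phases, $i$ on its right and $j$ on its left. When the edge is a plane curve, $\nu$ denotes the unit normal pointing from $i$ to $j$, $\kappa\nu$ the curvature vector, $s$ the arclength, and
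$$
f:=H_i-H_j .
$$

\begin{definition}[\bf Strong solution]\label{def:strong}
A strong solution of the network flow on an open interval $I$ is a family of maps $\gamma_e:[0,1]\times I\to\R^2$, indexed by the edges of a labelled graph and periodic for circles, with the following properties.
\begin{itemize}
\item[(a)] $\p_x\gamma_e(x,t)=\ell_e(t)\tau_e(x,t)$, where $\gamma_e$, $\ell_e\ge0$ and the unit vector $\tau_e$ are continuous, and $\tau_e(\cdot,t)$ is constant if $\ell_e(t)=0$. At each vertex the three endpoints coincide and the three outgoing unit tangents add up to zero.
\item[(b)] Where $\ell_e>0$, the interior of the edge is a smoothly moving curve with normal velocity $v=\kappa-f$.
\item[(c)] Locally in $I$, the function $\int\kappa^2ds$ is bounded, $\int\kappa_s^2\,ds$ is integrable, and the maps $\gamma_e$, $\ell_e$ are absolutely continuous in time with $\sup_x|\p_t\gamma_e|+|\dot\ell_e|\in L^4$.
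\end{itemize}
\end{definition}

As for the degenerate regular networks of \cite{MNPS}, edges may overlap or have zero length. Our main result is an analogue of Leray's structure theorem for the Navier--Stokes equations \cite{Le}.

\begin{theorem}[\bf Structure of planar GMM]\label{teo:main}
Let $\cM$ be a GMM starting from any $\cG\in\Pb$. After passing to a subsequence of time steps, there is a closed set $\Sigma\subset[0,\infty)$ with the following properties.
\begin{itemize}
\item[1)] For $0<t_1<t_2$ there is $C$ such that, for all $r\in(0,1)$, the set $\Sigma\cap[t_1,t_2]$ is covered by at most $C/r$ intervals of length $r^2$. In particular, $\Sigma$ has Hausdorff dimension at most $1/2$.
\item[2)] On each component $I$ of $(0,\infty)\setminus\Sigma$ there is a strong solution of the network flow such that $\p M_i(t)$ is contained in the union of the edges with label $i$. On compact subsets of $I$ and for small $h$, the interfaces of $\cA^{[t/h]}$ form an embedded copy of its labelled graph, and they converge to it edge by edge in $C^1$, uniformly in $t$.
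\item[3)] Let $H=0$. For every $t\in I$ the union of the edges is a finite embedded graph whose arcs meet at multiples of $\pi/3$; hence $\cM(t)$ has finitely many grains. For $i\le N$ the area $|M_i(t)|$ is affine on $I$, with slope in $\frac\pi3\Z$.
\end{itemize}
\end{theorem}

The last assertion is the von Neumann--Mullins law. The initial phases may have infinitely many components. Since each sheet of the limit satisfies its own equation, generic driving forces rule out multiplicities.

\begin{theorem}[\bf No loss of perimeter]\label{teo:BV}
Suppose that
\begin{equation}\label{nonres}
H_i+H_j\ne2H_l\qquad\text{whenever $i\ne l$ and $j\ne l$.}
\end{equation}
Then for every $\cG\in\Pb$, every GMM starting from $\cG$ and every $T>0$,
\begin{equation}\label{LS}
\int_0^T\Per(\cA^{[t/h]})\,dt\to\int_0^T\Per(\cM(t))\,dt ,
\end{equation}
and $\cM$ is a distributional solution in the sense of \eqref{BV1}--\eqref{BV3}.
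\end{theorem}

Thus the hypothesis of \cite{LS} is automatically satisfied. Condition \eqref{nonres} excludes finitely many hyperplanes. It holds, for example, if $H_i=3^i\eps$ for $i\le N$, with any $\eps>0$.

Both theorems rest on an $\eps$-regularity theorem for the discrete flow (Theorem \ref{teo:eps}). It says roughly that no topological change occurs if the energy drops by less than $\eps r$ in a time $r^2$. The difficulty is that a single change may cost an energy of order $\sqrt h$ only, which is invisible in the limit. We show in Proposition \ref{prop:noreturn} that such a loss is amplified through all scales up to $r$. The reason is that the length of a straight $120^\circ$ network in a large hexagon is quantized, so that a network which has lost a little length cannot become almost straight again. Between topological changes we propagate the $L^2$ norm of the curvature, with constants that do not depend on the lengths of the edges (Proposition \ref{prop:curv}).

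Several ingredients are known. The quantization comes from Maxwell's formula for the length of a Steiner network \cite{GP}, and its role recalls Brakke's popping soap film lemma \cite{Br}. The tangent angle modulo $\pi/3$ is used as in \cite{INS}. Proposition \ref{prop:curv} is a discrete counterpart of the integral estimates of \cite{MNT}; for two phases, propagation of regularity along the scheme was studied in \cite{JN}. The use of a forcing term to exclude multiplicities is in the spirit of \cite{Sch}.

The proof needs both the planar setting and equal surface tensions. We do not know whether edges of zero length, or overlapping edges when $H=0$, actually occur in a GMM, nor whether $\Sigma$ is always countable.

The paper is organized as follows. Section \ref{sec:notation} fixes the notation. Section \ref{sec:step} contains the basic estimates for the scheme, and Section \ref{sec:straight} the geometry of almost straight networks. The $\eps$-regularity theorem is proved in Section \ref{sec:eps}. Theorems \ref{teo:main} and \ref{teo:BV} are proved in Sections \ref{sec:main} and \ref{sec:BV}.

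\section{Notation and preliminaries}\label{sec:notation}

We write $B_\rho(x)$ for open discs, $B_\rho:=B_\rho(0)$, and $\mu(\psi):=\int\psi\,d\mu$. Sets of finite perimeter are identified with their points of density one. Until Section \ref{sec:main}, the constants $C,c>0$ depend only on $N$ and on the density bound $\Theta$, when one is present.

A \emph{regular network} is a finite union $\Gamma$ of embedded $C^{1,1}$ arcs and closed curves, called edges, which meet only at endpoints. At every endpoint, called a junction, three edges meet at angles $2\pi/3$. On an oriented edge, $\nu$ is the unit tangent $\tau$ rotated by $\pi/2$, and $\tau_s=\kappa\nu$. A \emph{triod} is a union of three half-lines meeting at angles $2\pi/3$.

The direction of $\tau$ modulo $\pi/3$ is continuous across junctions. Hence its oscillation on a connected part of $\Gamma$ is at most the integral of $|\kappa|$ over that part. Moreover,
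\begin{equation}\label{firstvar}
\int_\Gamma\dive_\tau X\,ds=-\int_\Gamma\kappa\,X\cdot\nu\,ds
\end{equation}
for Lipschitz fields $X$. The choice $X=x\,(1/\max\{|x|,\rho\}-1/r)_+$ gives
\begin{equation}\label{mono}
\frac{\cH^1(\Gamma\cap B_\rho)}\rho\le\frac{\cH^1(\Gamma\cap B_r)}r+\int_{\Gamma\cap B_r}|\kappa|\,ds,\qquad0<\rho<r\le\infty .
\end{equation}

A partition $\cA$ is a $(\Lambda,r_0)$-minimizer if $\Per(\cA,B_r(x))\le\Per(\cB,B_r(x))+\Lambda\sum_i|A_i\Delta B_i|$ for every partition $\cB$ which differs from $\cA$ only in a compact subset of a disc $B_r(x)$ with $r<r_0$. We use the following facts.

\begin{theorem}[\bf Almost minimizers]\label{teo:known}
\
\begin{itemize}
\item[(a)] \cite[Theorem 3.6]{BK} If $\cA$ is a $(\Lambda,r_0)$-minimizer, $x\in\p A_i$ and $\rho<\min\{r_0,c/\Lambda\}$, then $|B_\rho(x)\cap A_i|\ge c\rho^2$, $|B_\rho(x)\setminus A_i|\ge c\rho^2$ and $c\rho\le P(A_i,B_\rho(x))\le C\rho$.
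\item[(b)] \cite[Section 5]{CLM} If moreover $\cA\in\Pb$, then $\bigcup_i\p A_i$ is a regular network, and each edge separates two different phases.
\item[(c)] \cite{CLM}, \cite[Chapter 30]{Mag} A sequence of $(\Lambda_j,r_j)$-minimizers with $\Lambda_j\to0$ and $r_j\to\infty$ has a subsequence which converges locally, together with the interface measures, to a locally perimeter minimizing partition. The nontrivial minimizing cones are lines and triods.
\end{itemize}
\end{theorem}

The interface of the limit in (c) is itself empty, a line or a triod. Indeed, it has straight edges and density at most $3/2$ at infinity. If it has a junction, it is a cone by the monotonicity formula. Otherwise it is a union of parallel lines, and there is at most one of them.

\section{Estimates for the discrete flow}\label{sec:step}

Fix a discrete flow, set $\bH:=\max_iH_i$, and assume throughout that $\sqrt h\,\bH\le1$. A dilation by $1/r$ transforms it into a discrete flow with time step $h/r^2$ and forces $rH_i$. Empty phases remain empty and are discarded.

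In the $k$-th step, let $d_i$ be the signed distance from $\p A_i^{k-1}$, negative inside. Then $\min_id_i\le0$, and $d_i+d_j\ge0$ for $i\ne j$. With respect to compactly supported changes, $\cA^k$ minimizes
$$
\Per(\cA)+\sum_i\int_{A_i}g_i\,dx,\qquad g_i:=\frac{d_i}{2h}+H_i .
$$
We begin with the estimate asked for at the end of \cite[Section 4]{BK}.

\begin{proposition}[\bf $L^\infty$ estimate]\label{prop:Linfty}
For $k\ge1$ one has $|d_i|\le C\sqrt h$ on $\p A_i^k$ and a.e. on $A_i^k\Delta A_i^{k-1}$. Moreover, $\cA^k$ is a $(C/\sqrt h,\sqrt h)$-minimizer.
\end{proposition}

\begin{proof}
Rescale so that $h=1$. Suppose that $x\in A_i^k$ and $d_i(x)>NL$, with $L>4$. The numbers $d_j(x)$ leave a gap of length $L$ between their minimum and $d_i(x)$. Let $F$ be the union of the phases $A_j^k$ with $d_j(x)$ above the gap, and set $m(\rho):=|F\cap B_\rho(x)|>0$. If $j$ is above the gap and $l$ is below it, then $g_j-g_l\ge(L-4)/2$ in $B_1(x)$. Assigning $F\cap B_\rho(x)$ to the phase $l$, we obtain for a.e. $\rho<1$
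$$
\cH^1\big(\p^*F\cap\p^*A_l^k\cap B_\rho(x)\big)+\tfrac{L-4}2\,m(\rho)\le m'(\rho).
$$
Summing over $l$ gives $P(F\cap B_\rho(x))\le(N+1)m'(\rho)$, so $m(1/2)\ge c$ by the isoperimetric inequality. The second term gives $\pi\ge m(1)\ge e^{(L-4)/4}m(1/2)$. Hence $L\le C$, that is, $d_i\le C$ on $\overline{A_i^k}$ for every $i$. Since $-d_i\le d_j\le C$ on $\overline{A_j^k}$ for $j\ne i$, the first assertion follows.

If a disc of radius less than $1$ meets at least two phases, then $|g_i|\le C$ on it for each phase $i$ which it meets. In a competitor, the remaining phases can be merged inside the disc with one of these, without increasing the perimeter or the symmetric difference. This proves the second assertion.
\end{proof}

For $k\ge1$ the set $\Gamma_k:=\bigcup_i\p A_i^k$ is therefore a regular network. On an edge with labels $(i,j)$ the Euler--Lagrange equation reads
\begin{equation}\label{EL}
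\kappa=\frac{d_i-d_j}{2h}+f .
\end{equation}

\begin{lemma}[\bf Structure at scale $\sqrt h$]\label{lem:scale}
There is $\varrho=\varrho(N)>0$ such that, for $k\ge1$:
\begin{itemize}
\item[(a)] $|\kappa|\le C/\sqrt h$ on $\Gamma_k$;
\item[(b)] different junctions are at distance at least $\varrho\sqrt h$;
\item[(c)] points $x,y\in\Gamma_k$ with $|x-y|\le\varrho\sqrt h$ are joined in $\Gamma_k$ by a path of length at most $2|x-y|$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) follows from \eqref{EL}. Suppose that (b) or (c) fails for a sequence of pairs with $|x-y|/\sqrt h\to0$, and rescale so that $x=0$ and $|y|=1$. The curvatures tend to zero. By Theorem \ref{teo:known}, a subsequence of the length measures converges to a line or a triod with multiplicity one. By \eqref{mono}, a limit of junctions has density at least $3/2$, so it is the vertex of the triod. This proves (b). Consequently, in a large disc the rescaled network is a disjoint union of almost straight arcs and at most one almost straight triod. As the limit has multiplicity one, only one of these pieces meets $B_2$. It joins $x$ to $y$ by a path of length at most $2/\sqrt3+o(1)$, which proves (c).
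\end{proof}

Set $E_k:=E(\cA^k)$, $W_k:=\bigcup_iA_i^k\Delta A_i^{k-1}$ and
$$
\mu_k:=\cH^1\llcorner\Gamma_k,\qquad K_k:=\int\kappa^2d\mu_k,\qquad\cD_k:=\frac1{2h}\sum_i\chi_{A_i^k\Delta A_i^{k-1}}|d_i|\,dx .
$$
The dissipation and the swept area between two steps are the measures
$$
\cD_{k,l}:=\sum_{k<m\le l}\cD_m,\qquad\sigma_{k,l}:=\sum_{k<m\le l}\chi_{W_m}\,dx .
$$
By minimality, $\cD_{k,l}(\R^2)\le E_k-E_l$. In particular $\mu_k(\R^2)\le E_k\le E(\cG)$.

\begin{lemma}[\bf Localized energy inequalities]\label{lem:local}
Let $1\le k\le l$, $T:=(l-k)h$, and let $\psi\ge0$ be Lipschitz. Then
\begin{equation}\label{loc1}
\mu_l(\psi)+\cD_{k,l}(\psi)\le\mu_k(\psi)+\sigma_{k,l}\big(|\nabla\psi|+\bH\psi\big).
\end{equation}
If $|\nabla\psi|\le a\psi$ with $a\le1/\sqrt h$, then also
\begin{align}
\mu_l(\psi)+\tfrac12\cD_{k,l}(\psi)&\le e^{C(a+\bH)^2T}\mu_k(\psi),\label{loc2}\\
\sigma_{k,l}(\psi)^2&\le CT\,\cD_{k,l}(\psi)\max_{k\le m\le l}\mu_m(\psi),\label{loc3}\\
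h\int\psi\,(\kappa-f)^2d\mu_k&\le C\,\cD_k(\psi).\label{loc4}
\end{align}
\end{lemma}

\begin{proof}
Compare $\cA^m$ with the partition which equals $\cA^{m-1}$ in $U:=\{\psi>\lambda\}$ and $\cA^m$ elsewhere. For a.e. $\lambda>0$ this gives
$$
\mu_m(U)+\cD_m(U)\le\mu_{m-1}(U)+\cH^1(W_m\cap\{\psi=\lambda\})+\bH|W_m\cap U| .
$$
Integrating in $\lambda$ with the coarea formula and summing over $m$, we get \eqref{loc1}.

Now let $|\nabla\psi|\le a\psi$, so that $\psi$ varies by a bounded factor on discs of radius $C\sqrt h$. For $m\ge2$ and $\rho\le C\sqrt h$, the lower density estimate and Fubini's theorem bound the integral of $\psi$ over the $\rho$-neighbourhood of $\Gamma_{m-1}$ by $C\rho\,\mu_{m-1}(\psi)$. The set $W_m$ lies within distance $C\sqrt h$ of $\Gamma_{m-1}$. Splitting it at distance $bh$, we find
$$
\int_{W_m}\psi\,dx\le\frac2b\,\cD_m(\psi)+Cbh\,\mu_{m-1}(\psi)\qquad\text{for every }b>0 .
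$$
Summing and optimizing in $b$ gives \eqref{loc3}. Inserting the case $b=4(a+\bH)$ in \eqref{loc1} for one step, and iterating, gives \eqref{loc2}.

Finally, for $x\in\p A_i^k$ with $d_i(x)\ne0$, let $\rho:=c|d_i(x)|$. Here $c\le1/2$ is so small that the density estimates hold up to the radius $5\rho$. The disc $B_\rho(x)$ does not meet $\p A_i^{k-1}$, hence
$$
\int_{\p A_i^k\cap B_{5\rho}(x)}d_i^2\,ds\le C\rho^3\le C\int_{B_\rho(x)\cap(A_i^k\Delta A_i^{k-1})}|d_i|\,dx .
$$
Vitali's covering lemma and \eqref{EL} yield \eqref{loc4}.
\end{proof}

\section{Almost straight networks}\label{sec:straight}

Fix unit vectors $\xi_1,\xi_2,\xi_3$ with sum zero, in counterclockwise order. We call $\pm\xi_1,\pm\xi_2,\pm\xi_3$ the \emph{hexagonal directions}, and set
$$
\|x\|:=\max_a|\xi_a\cdot x|,\qquad Q_\rho:=\{\|x\|<\rho\}.
$$
Thus $Q_\rho$ is a regular hexagon whose normals are the hexagonal directions. Segments are allowed to be unbounded. A finite family $S$ of segments defines a measure $\mu_S$, in which overlaps are counted with multiplicity.

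\begin{lemma}[\bf Paths and junctions]\label{lem:paths}
Let $\Gamma$ be a regular network with $\int_{\Gamma\cap B_2}|\kappa|\,ds\le1/10$.
\begin{itemize}
\item[(a)] For every unit vector $e$, each junction in $B_2$ is joined to $\p B_2$ by a path in $\Gamma$ along which $\tau\cdot e\ge1/3$. Every component of $\Gamma\cap B_2$ reaches $\p B_2$.
\item[(b)] The disc $B_1$ contains at most $\cH^1(\Gamma\cap B_2)^2$ junctions.
\end{itemize}
\end{lemma}

\begin{proof}
(a) At each junction choose an outgoing edge with $\tau\cdot e\ge1/2$. Along it, $\tau\cdot e\ge2/5$. A component without junctions cannot be a closed curve, since its total curvature is too small.

(b) Consider a component of $\Gamma\cap B_2$. After a rotation, each of its edges has a \emph{class} $a\in\{1,2,3\}$, and an orientation, such that $|\tau-\xi_a|\le1/10$. At a junction all three classes occur, and the edges are all outgoing or all incoming. If the edges of class $3$ are deleted, the rest splits into disjoint paths along which $(\xi_1-\xi_2)\cdot x$ increases. They join two points of $\p B_2$. Deleting class $2$ instead gives a second family of paths, along which $(\xi_1-\xi_3)\cdot x$ increases.

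Let $Z$ belong to the first family and $Z'$ to the second. They meet only along edges of class $1$. At the initial junction of such an edge, $Z'$ arrives from the right of $Z$; at its final junction, $Z'$ leaves to the left of $Z$. Since $Z$ separates $B_2$, they share at most one edge, hence at most two junctions. Every junction lies on a path of each family, and a path meeting $B_1$ has length at least $2$. Summing over the components gives (b).
\end{proof}

\begin{lemma}[\bf Blow-up]\label{lem:blowup}
Let $\Gamma^j$ be regular networks with $\cH^1(\Gamma^j\cap B_\rho)\le\Theta\rho$ for all $\rho>0$ and $\int_{\Gamma^j}\kappa^2ds\to0$. Up to a subsequence and a fixed rotation, they converge locally to a family $S$ of at most $n_0(\Theta)$ segments with hexagonal directions, and $\cH^1\llcorner\Gamma^j\to\mu_S$. On bounded sets, every tangent of $\Gamma^j$ is within $o(1)$ of a hexagonal direction.
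\end{lemma}

\begin{proof}
In each fixed disc the total curvature tends to zero. By Lemma \ref{lem:paths}, the disc contains at most $4\Theta^2$ junctions for large $j$. Hence a subsequence converges locally in $C^1$, arc by arc, to a bounded number of points, segments and half-lines, together with at most $\Theta/2$ lines.

Take $\rho$ so large that $B_{\rho/2}$ contains all limits of junctions, and that the unbounded ends cross $\p B_\rho$ transversally, in the cyclic order of their directions. By Lemma \ref{lem:paths}(a), the components of $B_\rho\setminus\Gamma^j$ are simply connected. Suppose that one of them has $n$ corners at junctions and meets $\p B_\rho$ in $q\ge1$ arcs. The Gauss--Bonnet formula gives in the limit
$$
\sum_{l=1}^q(\pi+\alpha_l)+\frac\pi3\,n=2\pi,
$$
where $\alpha_l\ge0$ is the angle between the directions of the two ends which bound the $l$-th arc. So either $q=1$ and $\alpha_1\in\frac\pi3\Z$, or $q=2$ and $\alpha_1=\alpha_2=0$. Thus all ends have the same direction modulo $\pi/3$. Every component of $\Gamma^j\cap B_\rho$ contains an end, and the lemma follows.
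\end{proof}

\begin{lemma}[\bf Rigidity of directions]\label{lem:rigid}
Given $n_0$ and $\delta>0$, there is $\eta>0$ with the following property. Let $S$ be a family of at most $n_0$ segments with hexagonal directions. Let $\Gamma\ni0$ be a regular network such that
$$
\int_{\Gamma\cap B_1}\kappa^2ds\le\eta,\qquad\Big|\int_\Gamma\zeta\,ds-\mu_S(\zeta)\Big|\le\eta
$$
for all $1$-Lipschitz $\zeta$ supported in $B_1$. Then $S$ meets $B_1$, and each tangent of $\Gamma$ at $0$ makes an angle less than $\delta$ with a hexagonal direction. If all segments of $S$ meeting $B_1$ are parallel to $\xi$, then $0$ is not a junction and that direction is $\pm\xi$.
\end{lemma}

\begin{proof}
Take a sequence with $\eta\to0$ along which the families $S$ converge, say to $S_\infty$. The length of $\Gamma$ in $B_{3/4}$ is bounded, so its total curvature there tends to zero. By Lemma \ref{lem:paths}, the component of $\Gamma\cap B_{1/4}$ through $0$ has boundedly many edges and reaches $\p B_{1/4}$. One of its edges therefore converges to a nontrivial segment contained in $S_\infty$. The first assertion follows, because the direction modulo $\pi/3$ is almost constant on the component.

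In the parallel case, apply Lemma \ref{lem:paths}(a) with $e\perp\xi$. A junction in $B_{1/8}$ would produce in the limit a connected subset of $S_\infty\cap B_1$ which is not contained in a line parallel to $\xi$. This is impossible. So the edge through $0$ has length at least $1/8$, and its limit is parallel to $\xi$.
\end{proof}

\begin{lemma}[\bf Quantization of length]\label{lem:quant}
Let $\delta<\pi/12$, and let $\Gamma$ be a regular network whose tangents in $\overline{Q_\rho}$ make angles at most $\delta$ with hexagonal directions. Suppose that $\Gamma$ meets $\p Q_\rho$ in $m$ points, which are neither junctions nor corners of $Q_\rho$, and that the tangent at each of them makes an angle at most $\delta$ with the normal to $\p Q_\rho$. Then
$$
m\rho\le\cH^1(\Gamma\cap Q_\rho)\le\frac{m\rho}{\cos\delta}.
$$
\end{lemma}

\begin{proof}
Let $\xi$ be the hexagonal direction closest to $\tau$. It is constant on each arc, so that $\xi\cdot\tau=(\xi\cdot x)_s$. The contributions of the three edges at a junction cancel, and each point of $\Gamma\cap\p Q_\rho$ contributes $\rho$. Hence $\int_{\Gamma\cap Q_\rho}\xi\cdot\tau\,ds=m\rho$.
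\end{proof}

\section{An $\eps$-regularity theorem for the discrete flow}\label{sec:eps}

Set $\Lambda_H:=\bH+\bH^2E(\cG)$. Like $K_k$, this quantity scales as the inverse of a length.

\subsection{Small energy drop implies small steps}

\begin{proposition}[\bf From scale $r$ to scale $\sqrt h$]\label{prop:noreturn}
Given $\Theta\ge1$ and $\eta>0$, there is $\eps>0$ with the following property. Let $k\ge1$ and $r\ge\sqrt h$. Suppose that $\mu_k(B_\rho(x))\le\Theta\rho$ for all $x$ and $\rho$, and that
$$
r(K_k+\Lambda_H)\le\eps,\qquad E_k-E_l\le\eps r\quad\text{whenever }0\le(l-k)h\le r^2 .
$$
Then $\cD_{k+1}(B_{\sqrt h}(x))\le\eta\sqrt h$ for every $x\in\R^2$.
\end{proposition}

\begin{proof}
Shift the indices so that $k=0$. We choose first a large number $M$, and then $\eps\le1/M$. For $\sqrt h\le\rho\le r$ define the local loss of length
$$
D(\rho):=\frac1\rho\sup\Big\{(\mu_0-\mu_l)\big(e^{-|\cdot-y|/(M\rho)}\big):\ y\in\R^2,\ 0\le lh\le\rho^2\Big\}.
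$$
We shall prove that
\begin{equation}\label{induction}
D(r)\le M^{-1/2},\qquad\text{and}\qquad D(2\rho)\le M^{-1/2}\ \Longrightarrow\ D(\rho)\le M^{-1/2}
\end{equation}
for $\sqrt h\le\rho\le r/2$.

When working at the scale $\rho$ we rescale so that $\rho=1$. Then $h\le1$ and $K_0+\Lambda_H\le\eps$. For $0\le l'\le l\le4/h$, inequality \eqref{loc2} gives
\begin{gather}
\mu_l\big(e^{-|\cdot-y|/L}\big)\le CL\qquad\text{for }L\ge1,\label{mass}\\
\mu_l(\psi)+\tfrac12\cD_{l',l}(\psi)\le\mu_{l'}(\psi)+CM^{-2}\mu_0(\psi)\qquad\text{if }|\nabla\psi|\le3\psi/M.\label{almostmono}
\end{gather}
The proposition follows from \eqref{induction}. Indeed, $D(\rho)\le M^{-1/2}$ for some $\rho\in[\sqrt h,2\sqrt h)$, and then \eqref{almostmono} yields $\cD_1(B_{\sqrt h}(y))\le CM^{-1/2}\sqrt h$.

\smallskip
{\it Step 1: the scale $r$.} Let $r=1$, $lh\le1$ and $\psi:=e^{-|\cdot-y|/M}$. Since $\cD_{0,l}(\R^2)\le\eps$, inequalities \eqref{loc3} and \eqref{mass} give $\sigma_{0,l}(|\nabla\psi|+\bH)\le C\sqrt\eps$. Applying \eqref{loc1} to $1-\psi$, we obtain
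$$
(\mu_0-\mu_l)(\psi)\le E_0-E_l+\sigma_{0,l}(|\nabla\psi|+2\bH)\le C\sqrt\eps .
$$
This is at most $M^{-1/2}$ if $\eps$ is small.

\smallskip
{\it Step 2: a later slice which is almost straight.} From now on $\rho=1$ and $D(2)\le M^{-1/2}$. Let $\psi_y:=e^{-|\cdot-y|/(2M)}$ and $lh\le4$. By \eqref{mass} and \eqref{almostmono},
\begin{equation}\label{smalldiss}
\cD_{0,l}(\psi_y)\le CM^{-1/2}.
\end{equation}
Inequality \eqref{loc3}, for the weights $\psi_y$ and $e^{-|\cdot-y|}\le\psi_y$, gives $\sigma_{0,l}(\psi_y)\le CM^{1/4}$ and $\sigma_{0,l}(B_1(y))\le CM^{-1/4}$. Let $\zeta$ be $1$-Lipschitz and supported in $B_1(y)$. Applying \eqref{loc1} to $2\psi_y\pm\zeta\ge0$, we find
\begin{equation}\label{close}
|(\mu_l-\mu_0)(\zeta)|\le2(\mu_0-\mu_l)(\psi_y)+\frac CM\,\sigma_{0,l}(\psi_y)+C\sigma_{0,l}(B_1(y))\le CM^{-1/4}.
\end{equation}

By translation it suffices to consider the centre $y=0$ in the definition of $D(1)$. Let $R_*:=3\cdot10^{5n_0}M^{9/8}$, where $n_0=n_0(\Theta)$ comes from Lemma \ref{lem:blowup}. The disc $B_{R_*}$ is covered by $CM^{1/4}$ discs of radius $M$. By \eqref{loc4} and \eqref{smalldiss}, we can therefore fix an index $l$ such that
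\begin{equation}\label{goodslice}
1\le lh\le4,\qquad\int_{B_{R_*}}\kappa^2d\mu_l\le CM^{-1/4}.
\end{equation}

\smallskip
{\it Step 3: this slice has lost almost no length.} Fix $\delta>0$ small in terms of $\Theta$, and $M$ large in terms of $\Theta$, $\delta$ and $\eta$. Suppose that the implication in \eqref{induction} fails for a sequence of discrete flows with $\eps\to0$. By Lemma \ref{lem:blowup} we may assume that $\Gamma_0$ converges to a family $S$ of at most $n_0$ segments with hexagonal directions. Among the numbers $10^{5i}M^{9/8}$, $i=0,\dots,n_0$, choose $R$ such that no line supporting a segment of $S$ has distance from the origin in $[R/100,100R]$.

Let $R\le\|x\|\le2R$. A segment of $S$ meeting $B_1(x)$ lies on a line passing within $R/100$ of the origin. So $x$ is near the middle of a side of $Q_{\|x\|}$, and the segment is normal to that side.

By \eqref{close} and \eqref{goodslice}, Lemma \ref{lem:rigid} applies around every point of $\Gamma_l\cap\overline{Q_{2R}}$. Hence $\Gamma_l$ satisfies the hypotheses of Lemma \ref{lem:quant} in $Q_\lambda$ for all $\lambda\in[R,2R]$. By transversality, the number $m'$ of boundary points does not depend on $\lambda$. The same holds for $\Gamma_0$, with a number $m\le2\Theta$ of boundary points and with $o(1)$ in place of $\delta$.

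The set $\Gamma_0\cap Q_R$ is covered by $CR$ unit discs. A partition of unity and \eqref{close} give
$$
\frac{m'(R+2)}{\cos\delta}\ge\mu_l(Q_{R+2})\ge\mu_0(Q_R)-CM^{-1/4}R\ge(m-CM^{-1/4})R .
$$
As $m$ and $m'$ are integers, $m'\ge m$. Therefore
\begin{equation}\label{noloss}
\mu_l(Q_\lambda)\ge m\lambda\ge\mu_0(Q_\lambda)-o(1)\qquad\text{uniformly for }\lambda\in[R,2R].
\end{equation}

\smallskip
{\it Step 4: conclusion.} Consider the weight
$$
\Psi:=e^{-(\|\cdot\|-R)_+/M}=\frac1M\int_R^\infty e^{-(\lambda-R)/M}\chi_{Q_\lambda}\,d\lambda .
$$
It satisfies $M^{-2}\mu_0(\Psi)\le CM^{-7/8}$. By \eqref{noloss} and the density bound for $\mu_0$,
$$
(\mu_0-\mu_l)(\Psi)\le o(1)+CRe^{-R/M}\le CM^{-7/8}.
$$
Let $\psi:=e^{-|\cdot|/M}\le\Psi$ and $l'h\le1$. Apply \eqref{almostmono} to $\Psi-\psi/2$ between $0$ and $l'$, and to $\Psi$ between $l'$ and $l$. The sum of the two inequalities gives
$$
\tfrac12(\mu_0-\mu_{l'})(\psi)\le(\mu_0-\mu_l)(\Psi)+CM^{-7/8}\le CM^{-7/8}.
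$$
For large $M$ this is less than $\frac14M^{-1/2}$, a contradiction.
\end{proof}

Let $k\ge2$. We mark with a minus sign the objects related to $\Gamma_{k-1}$, and prolong each edge $e^-$ of $\Gamma_{k-1}$ beyond its endpoints by tangent segments. We call the $k$-th step \emph{$\delta$-small} if there is an isomorphism $e\mapsto e^-$ of the labelled graphs $\Gamma_k$ and $\Gamma_{k-1}$ such that:
\begin{itemize}
\item corresponding junctions are at distance at most $\delta\sqrt h$;
\item each edge $e$ is a normal graph $x=\Pi(x)+u(x)\,\nu^-(\Pi(x))$ over an arc of the prolonged edge $e^-$, with $|u|\le\delta\sqrt h$;
\item the angle $\beta$ from $\tau^-\circ\Pi$ to $\tau$ satisfies $|\beta|\le\delta$.
\end{itemize}
We always take $\delta$ small compared with the constants of Lemma \ref{lem:scale}.

\begin{lemma}[\bf Small steps]\label{lem:small}
For every $\delta>0$ there is $\eta>0$ such that the $k$-th step is $\delta$-small whenever $k\ge2$ and $\cD_k(B_{\sqrt h}(x))\le\eta\sqrt h$ for all $x$.
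\end{lemma}

\begin{proof}
Let $h=1$, and take a sequence with $\eta\to0$, translated arbitrarily. By Lemma \ref{lem:scale}, along a subsequence both networks converge locally in $C^1$ to labelled networks, without collapse or overlap of edges. By \eqref{loc3} the two limit partitions coincide, and so do the limit networks. Thus, for small $\eta$, near every point the two labelled networks are $C^1$-close to the same arc, or to the same three arcs with a junction. This matches the junctions. Away from them, the nearest point projection is a bijection which matches the edges.
\end{proof}

\subsection{Propagation of the curvature bound}

Consider a $\delta$-small step. Regard $\Pi$ as a map between arclengths, and write $\kappa^-$ also for $\kappa^-\circ\Pi$. Then
\begin{equation}\label{graph}
u_s=\sin\beta,\qquad\Pi_s=\frac{\cos\beta}{1-u\kappa^-},\qquad\beta_s=\kappa-\kappa^-\Pi_s .
\end{equation}
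Set $w:=u/h+f$. Like $\kappa$, this function changes sign with the orientation. At a junction $p$ of $\Gamma_k$ we orient the three edges away from $p$, and denote the corresponding boundary values by an index $a=1,2,3$. Define
$$
A_p:=\bH+\max_a|w_a|,\qquad X_k^2:=\bH^2+\sup w^2+\sum_pA_p^2,\qquad Z_k:=\int w_s^2\,d\mu_k .
$$

\begin{proposition}[\bf Curvature estimate]\label{prop:curv}
Given $\Theta\ge1$, there are $\delta,\eps_1>0$ with the following property. Let $r\ge\sqrt h$ and let the $k$-th step be $\delta$-small. Suppose that $\mu_{k-1}(B_\rho(x))\le\Theta\rho$ for all $x$ and $\rho$, and that $r(K_{k-1}+\Lambda_H)\le\eps_1$. Then
$$
K_k+hZ_k\le K_{k-1}+\frac{Ch}{r^2}\,(K_{k-1}+\Lambda_H),\qquad X_k^4\le C\Big(\frac{Z_k}r+\frac1{r^4}\Big).
$$
\end{proposition}

\begin{proof}
Let $r=1$ and $\eps_1\le\delta$. Then $|w|$, $\bH$ and $A_p$ are at most $C\delta/\sqrt h$. Write $X:=X_k$, $Z:=Z_k$ and $Y:=\int w^2d\mu_k$.

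\smallskip
{\it Step 1: the junctions.} Let $q:=p-p^-$. Let $U_p$ be the union of the initial arcs of the three edges at $p^-$ which are not covered by $\Pi$. Its length is at most $C|q|$, so $\omega_p:=\int_{U_p}|\kappa^-|\,ds\le C\delta$. The prolongations are straight, hence
$$
u_a=q\cdot\nu_a^-(p^-)+O(|q|\omega_p),\qquad\beta_a-\beta_b=O(\omega_p).
$$
The three normals add up to zero, and so do the three values of $f$. It follows that
\begin{equation}\label{junction}
|q|\le ChA_p,\qquad\Big|\sum_aw_a\Big|\le CA_p\omega_p\le C\delta A_p,
\end{equation}
and, by the Cauchy--Schwarz inequality,
\begin{equation}\label{bdterm}
2\Big|\sum_aw_a\beta_a\Big|\le CA_p\omega_p\le\int_{U_p}(\kappa^-)^2ds+ChA_p^3 .
\end{equation}

Call \emph{layer} at $p$ the union of the three initial arcs of $\Gamma_k$ of length $40|q|$. At arclength $s$ from $p$ we have $|u|\le2|q|+\delta s$, while $\Pi$ is at arclength at least $s/2-2|q|$ from $p^-$. So for $x$ outside the layers, $\Pi(x)$ is at arclength more than $4|u|$ from the endpoints of $e^-$. By Lemma \ref{lem:scale}(a),(c), it is the point of $\Gamma_{k-1}$ nearest to $x$. Then $d_i=-d_j=u$, and \eqref{EL} gives $\kappa=w$. In the layer at $p$, the functions $|d_i|$, $|d_j|$ and $|u|$ are at most $C|q|$, so that $|\kappa|+|w|\le CA_p$. Consequently
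\begin{equation}\label{layer}
\int(\kappa-w)^2d\mu_k+|K_k-Y|\le Ch\sum_pA_p^3 .
\end{equation}

\smallskip
{\it Step 2: the energy identity.} Multiply the last equation in \eqref{graph} by $2w$ and integrate by parts. Since $\beta w_s=\beta\sin\beta/h\ge hw_s^2$,
$$
2\int w\kappa\,d\mu_k+2hZ\le\int w^2\Pi_s\,d\mu_k+\int(\kappa^-)^2\Pi_s\,d\mu_k+2\sum_p\Big|\sum_aw_a\beta_a\Big| .
$$
The second integral on the right equals $K_{k-1}-\sum_p\int_{U_p}(\kappa^-)^2ds$. Moreover $2w\kappa=w^2+\kappa^2-(\kappa-w)^2$ and $\Pi_s\le1+2h(|w|+\bH)|\kappa^-|$. With \eqref{bdterm} and \eqref{layer} we obtain
\begin{equation}\label{energy}
K_k+2hZ\le K_{k-1}+Ch\,(\sup|w|+\bH)^2\sqrt{YK_{k-1}}+Ch\sum_pA_p^3 .
\end{equation}

\smallskip
{\it Step 3: interpolation.} We claim that, for $x\in\Gamma_k$ and $0<\lambda\le1$,
\begin{equation}\label{GN}
w(x)^2\le C\bH^2+C\int_{B_1(x)}\big(\lambda w_s^2+\lambda^{-1}w^2\big)\,d\mu_k .
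\end{equation}
For small $\eps_1$, the total curvature of $\Gamma_{k-1}$ in any disc of radius $4$ is at most $1/10$. By Lemma \ref{lem:paths}(b), $\Gamma_k$ has at most $J=J(\Theta)$ junctions in any unit disc. Furthermore, $\oint\kappa\,ds=0$ on every cycle of $\Gamma_k$ of length at most $1$. Indeed, the corresponding cycle of $\Gamma_{k-1}$ turns in the same way at the junctions, so it has the same integral of the curvature. This integral lies in $\frac\pi3\Z$ and has modulus at most $1/10$. For the same reason there is no closed edge of length at most $1$.

Let $b:=6^{-J-1}|w(x)|$. We may assume that $b>\bH+\big(\lambda\int_{B_1(x)}w_s^2\,d\mu_k\big)^{1/2}$. Leave $x$ in the direction for which $w>0$, and at each junction take the outgoing edge with the larger value of $w$. Stop after a length $\lambda$, or on reaching a junction for the second time. Along each edge $w$ varies by less than $b$. By \eqref{junction}, if the incoming value at $p$ is at least $\bH$, the chosen outgoing value is at least one third of it, and at least $cA_p$. By induction, $w$ stays above half of its initial value on each edge, and above $b$ on the whole path.

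Suppose that the path closes up into a cycle. Its edges have length at least $\varrho\sqrt h$. Comparing $\kappa$ with $w$ as in Step 1, and summing over the junctions of the cycle, we get
$$
\oint\kappa\,ds\ge\sum_p\big(c\sqrt h\,A_p-ChA_p^2\big)>0
$$
for small $\delta$, which is impossible. So the path has length $\lambda$. It covers no arc more than twice, whence $\lambda b^2\le2\int_{B_1(x)}w^2d\mu_k$. This proves \eqref{GN}.

The unit discs centred at the junctions have bounded overlap, and each contains a length at least $c$ of the network. So there are at most $CE(\cG)$ junctions, and summing \eqref{GN} gives
\begin{equation}\label{GN2}
X^2\le C\big(\lambda Z+\lambda^{-1}Y+\Lambda_H\big),\qquad0<\lambda\le1 .
\end{equation}

\smallskip
{\it Step 4: absorption.} Let $y:=K_{k-1}+\Lambda_H\le1$. The choice $\lambda=\sqrt h$ shows that
$$
h\sum_pA_p^3\le C\delta\sqrt h\,X^2\le C\delta\,(hZ+Y+\Lambda_H).
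$$
The middle term on the right of \eqref{energy} is at most $C\delta^2\sqrt{Yy}$. For small $\delta$, \eqref{layer} and \eqref{energy} therefore imply $Y\le2y$. Optimizing $\lambda$ in \eqref{GN2}, we now get $X^2\le C(\sqrt{yZ}+y)$, which gives the second assertion. Finally, by Young's inequality the last two terms of \eqref{energy} are bounded by $Ch(X^2y+X^3)\le hZ+Chy$.
\end{proof}

\begin{theorem}[\bf $\eps$-regularity]\label{teo:eps}
Given $\Theta\ge1$, there is $\eps_0=\eps_0(N,\Theta)>0$ with the following property. Let $k_0\ge1$ and $r\ge\sqrt h$. Suppose that $\mu_{k_0}(B_\rho(x))\le\Theta\rho$ for all $x$ and all $\rho\ge r$, and that
$$
r(K_{k_0}+\Lambda_H)\le\eps_0,\qquad E_{k_0}-E_k\le\eps_0r\quad\text{whenever }0\le(k-k_0)h\le2r^2 .
$$
Then, for $0<(k-k_0)h\le r^2$, the $k$-th step is $\delta$-small, with $\delta=\delta(N,\Theta)$. In particular, the labelled graph $\Gamma_k$ does not change. Moreover,
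\begin{equation}\label{epsbound}
K_k+h\sum_{k_0<m\le k}Z_m\le C(K_{k_0}+\Lambda_H),\qquad h\sum_{k_0<m\le k}X_m^4\le\frac C{r^2}.
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{loc2} with $\psi=e^{-|\cdot-x|/\rho}$, we have $\mu_k(B_\rho(x))\le C\rho$ for $\rho\ge r$ and $0\le(k-k_0)h\le r^2$. As long as $rK_k\le1$, inequality \eqref{mono} extends this to all $\rho>0$, with a constant $\Theta'=\Theta'(N,\Theta)$. For this $\Theta'$, take $\delta$ and $\eps_1$ from Proposition \ref{prop:curv}, then $\eta$ from Lemma \ref{lem:small}, and then $\eps$ from Proposition \ref{prop:noreturn}.

Suppose that $r(K_k+\Lambda_H)\le\min\{\eps,\eps_1,1\}$. By Proposition \ref{prop:noreturn} and Lemma \ref{lem:small}, the next step is $\delta$-small. By Proposition \ref{prop:curv}, it increases $K_k+\Lambda_H$ by a factor of at most $1+Ch/r^2$. If $\eps_0$ is small, the induction therefore continues as long as $(k-k_0)h\le r^2$. Summing the inequalities of Proposition \ref{prop:curv} gives \eqref{epsbound}.
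\end{proof}

\section{Regularity of GMM}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{teo:main}]
Constants may now depend on the flow and on a compact interval of times, but not on $h$. By \eqref{loc2}, Helly's theorem and a diagonal argument, we may assume that $\mu_{[t/h]}\to\mu_t$ weakly and $E_{[t/h]}\to\mathcal E(t)$ for all $t>0$. The function $\mathcal E$ is nonincreasing, and
\begin{equation}\label{limitmono}
\mu_{t'}(\psi)\le e^{C(a+\bH)^2(t'-t)}\mu_t(\psi)\qquad\text{if }0<t<t',\ |\nabla\psi|\le a\psi .
\end{equation}
Call $t>0$ \emph{regular} if it has a neighbourhood in which, for all small $h$, every step is $\delta$-small and
\begin{equation}\label{regular}
\max_kK_k+h\sum_k(Z_k+X_k^4)\le C .
\end{equation}
The set $\Sigma$ of all other times in $[0,\infty)$ is closed.

\smallskip
{\it Step 1: almost every time is regular.} Set $\Delta(t,r):=\mathcal E(t-2r^2)-\mathcal E(t+2r^2)$. By \eqref{loc4}, for small $h$ there is $k_0$ such that
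\begin{equation}\label{k0}
t-\frac{r^2}2\le k_0h\le t-\frac{r^2}4,\qquad K_{k_0}\le C\Big(1+\frac{\Delta(t,r)}{r^2}\Big).
\end{equation}
If $\mathcal E$ is differentiable at $t$, this bound is uniform as $r\to0$. By \eqref{mono} with outer radius $\infty$, the density ratios of $\mu_{k_0}$ are then at most $(K_{k_0}E(\cG))^{1/2}$, uniformly in $r$. For small $r$, Theorem \ref{teo:eps} applies and shows that $t$ is regular.

\smallskip
{\it Step 2: the limit on a regular interval.} Fix a compact interval of regular times. For small $h$ the labelled graph is constant on it. The total curvature and the density ratios are bounded, so Lemma \ref{lem:paths}(b) bounds the number of junctions, and the total curvature bounds the number of closed edges. Along a subsequence, the graph does not depend on $h$.

Parametrize each edge on $[0,1]$ with constant speed, by a map $\gamma_e^k$, and let $\ell_e^k$ be its length. On closed edges let $\Pi$ match the origins. By \eqref{graph}, $\int|\Pi_s-1|\,d\mu_k\le C(hX_k+h^2Z_k)$. Together with \eqref{junction} this gives
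$$
|\ell_e^k-\ell_e^{k-1}|+\sup|\gamma_e^k-\gamma_e^{k-1}|\le C(hX_k+h^2Z_k).
$$
By \eqref{regular}, a subsequence converges uniformly to maps $\gamma_e$, $\ell_e$ with the time regularity required in Definition \ref{def:strong}(c). The bound on $K_k$ upgrades the convergence to $C^1$ in space.

The unit tangents converge as well, also on collapsing edges. Indeed, their oscillation on an edge is at most $C\sqrt{\ell_e^k}$, they turn by fixed angles at the junctions, and by Lemma \ref{lem:paths}(a) each component of the graph has an edge of length at least $c$. This proves property (a).

Near an interior point of an edge with $\ell_e>0$, the discrete edges are graphs of functions $U^k(z)$ with equicontinuous slopes, and they do not meet the layers. Hence
$$
\frac{U^k-U^{k-1}}h=\Big(\sqrt{1+(U_z^k)^2}+o(1)\Big)(\kappa-f),
$$
where $\kappa$ is bounded in $L^2$. The limit $U$ has H\"older continuous slope and satisfies
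\begin{equation}\label{PDE}
U_t=\frac{U_{zz}}{1+U_z^2}-f\sqrt{1+U_z^2}
\end{equation}
almost everywhere, with both sides in $L^2$. It is therefore smooth, which proves (b). The remaining bounds in (c) follow from \eqref{regular} by lower semicontinuity. Clearly $\mu_t$ is the sum of the length measures of the edges, and $\p M_i(t)$ is contained in the edges with label $i$. A diagonal argument over compact intervals proves assertion 2).

\smallskip
{\it Step 3: evolution formulas.} For smooth $\phi(x,t)$ and a.e. regular $t$,
\begin{align}
\frac d{dt}\mu_t(\phi)&=\int\big(\p_t\phi+(\nabla\phi\cdot\nu-\phi\kappa)v\big)\,d\mu_t,\label{evol1}\\
\frac d{dt}\int_{M_i(t)}\phi\,dx&=\int_{M_i(t)}\p_t\phi\,dx+\sum_e\int_{\gamma_e}\phi\,v\,ds .\label{evol2}
\end{align}
In \eqref{evol2}, $\phi$ has compact support and the sum is over the edges with label $i$, oriented so that this phase is on the right.

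To prove \eqref{evol1}, differentiate the absolutely continuous function $\ell_e\int_0^1\phi(\gamma_e,t)\,dx$. On $\{\ell_e>0\}$ the usual first variation formula holds, by mollification in time, with the boundary term $[\phi\,\p_t\gamma_e\cdot\tau_e]_0^1$. Almost everywhere on $\{\ell_e=0\}$ both sides of that formula vanish, because $\dot\ell_e=0$, the two endpoints have the same velocity, and $\tau_e$ is constant. In the sum over $e$ the boundary terms cancel at the vertices. Formula \eqref{evol2} is proved in the same way, after writing $\int_{M_i(t)}\phi\,dx$ as a line integral over the edges. The identity \eqref{firstvar} also passes to the limit.

\smallskip
{\it Step 4: the size of $\Sigma$.} We first obtain a density bound which does not depend on the curvature, by Huisken's computation \cite{Hu}. Let
$$
\Phi(x,t):=\frac{e^{-|x-y|^2/(4(t_0-t))}}{\sqrt{t_0-t}},\qquad F(t):=\mu_t(\Phi(\cdot,t)),\qquad g:=\kappa-\frac{\nabla\Phi\cdot\nu}\Phi .
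$$
From \eqref{evol1} and \eqref{firstvar}, for a.e. $t<t_0$,
$$
F'(t)=\int\Phi\,(-g^2+fg)\,d\mu_t\le\tfrac14\bH^2F(t).
$$
The measures $\mu_t$ are supported in a fixed ball, on which $\log\Phi$ is Lipschitz away from $t=t_0$. So \eqref{limitmono} shows that $F$ has locally bounded variation, and that the singular part of its derivative is nonpositive. Hence $e^{-\bH^2t/4}F(t)$ is nonincreasing. Taking $t_0=t+\rho^2$ and comparing the times $t$ and $t/2$, we get
\begin{equation}\label{entropy}
\mu_t(B_\rho(y))\le C\,e^{\bH^2t/4}\,E(\cG)\,t^{-1/2}\rho\qquad\text{for all }t,\rho>0 .
\end{equation}

Let $t\in[t_1,t_2]$, let $r$ be small, and choose $k_0$ as in \eqref{k0}. By \eqref{entropy} at the time $t-r^2$, weak convergence and \eqref{loc2}, the density hypothesis of Theorem \ref{teo:eps} holds for small $h$, with $\Theta$ independent of $t$ and $r$. Thus there are $\eps,r_0>0$ such that
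$$
\Delta(t,r)\ge\eps r\qquad\text{for all }t\in\Sigma\cap[t_1,t_2],\ r\le r_0 .
$$
Since $\mathcal E$ is monotone, a disjoint family of intervals $[t-2r^2,t+2r^2]$ with centres in $\Sigma\cap[t_1,t_2]$ has at most $E(\cG)/(\eps r)$ members. This proves 1).

\smallskip
{\it Step 5: contacts between edges.} Let $t$ be regular, and let $P$ be the finite set of positions of the vertices at time $t$. Finitely many arcs pass through a point $x\notin P$. They are tangent there, because a transversal crossing would persist in the embedded networks $\Gamma_k$. Near $(x,t)$ they are graphs of smooth solutions of \eqref{PDE}, each with its own value of $f$. By Lemma \ref{lem:scale}(c), the order of the corresponding discrete graphs does not change in a small step. Hence
\begin{equation}\label{ordered}
U_1\le\dots\le U_m\qquad\text{in a neighbourhood of }(x,t),
\end{equation}
and the phase above $U_a$ is the phase below $U_{a+1}$.

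Now let $H=0$. By the strong maximum principle, these graphs coincide near $x$ at time $t$. So the union of the edges, with $P$ removed, is a finite disjoint union of smooth curves. Apply Lemma \ref{lem:blowup} to the networks $\Gamma_{[t/h]}$, dilated about a point of $P$ by factors which diverge slowly. It shows that all tangents at that point agree modulo $\pi/3$.

Finally, by \eqref{evol2}, the derivative of $|M_i(t)|$ is the integral of $\kappa$ along closed circuits, whose tangent turns by $\pi/3$ at each vertex. It belongs to $\frac\pi3\Z$ and is continuous on $I$, hence constant. This proves 3).
\end{proof}

\begin{remark}
Suppose that $H=0$ and that no edge has zero length at a regular time. Near that time the maps $\gamma_e$ have one time derivative and two space derivatives in $L^4$. By \cite[Theorem 1.1]{GMP}, the solution is then the classical one, and is smooth up to the junctions.
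\end{remark}

\section{Convergence of perimeters in the presence of driving forces}\label{sec:BV}

Let $\nu_i$ be the outer normal of $M_i(t)$. As in \cite{LS,LO}, we call $\cM$ a \emph{distributional solution} if there are functions $v_i$ such that
\begin{gather}
\p_t\chi_{M_i}=v_i\,\cH^1\llcorner\p^*M_i(t)\,dt\qquad\text{in }\R^2\times(0,\infty),\label{BV1}\\
\sum_i\int_{\p^*M_i(t)}\big(\dive_\tau X+(v_i+2H_i)\,X\cdot\nu_i\big)\,d\cH^1=0\label{BV2}
\end{gather}
for a.e. $t>0$ and all $X\in C_c^1(\R^2;\R^2)$, and
\begin{equation}\label{BV3}
E(\cM(T))+\frac12\sum_i\int_0^T\!\!\int_{\p^*M_i(t)}v_i^2\,d\cH^1dt\le E(\cG)\qquad\text{for all }T>0 .
\end{equation}
By \cite[Theorem 5.1]{BK}, a GMM attains its initial datum in $L^1$ whenever $|\p G_i|=0$ for all $i$.

\begin{proof}[Proof of Theorem \ref{teo:BV}]
Take the subsequence of Theorem \ref{teo:main}, a regular time $t$ and a point $x\notin P$. Suppose that $m\ge2$ in \eqref{ordered}. Let $i$, $l$, $j$ be the phases below, between and above two consecutive graphs $U_a\le U_{a+1}$. Their difference has an interior minimum at $(x,t)$, so the two graphs have the same slope and the same velocity there. By \eqref{PDE}, their curvatures at $x$ differ by
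$$
(H_l-H_j)-(H_i-H_l),
$$
which is not zero by \eqref{nonres}. Hence the graphs are pairwise distinct at time $t$ in a punctured neighbourhood of $x$.

Thus all but countably many points of the network lie on exactly one arc. Near such a point the arc separates two different phases of $\cM(t)$. Therefore
\begin{equation}\label{unit}
\mu_t=\cH^1\llcorner\bigcup_i\p^*M_i(t),\qquad\Per(\cA^{[t/h]})\to\Per(\cM(t))\qquad\text{for all }t\notin\Sigma .
\end{equation}
Dominated convergence gives \eqref{LS} along the subsequence. Every subsequence of the original time steps has such a further subsequence, so \eqref{LS} holds for the whole sequence.

Let $v_i$ be the velocity of the strong solution in the direction $\nu_i$. Then \eqref{BV2} follows from \eqref{firstvar}, \eqref{unit} and $\kappa=v+f$. By \eqref{evol1} and \eqref{evol2}, $\mathcal E'(t)=-\int v^2d\mu_t$ for a.e. $t$. Since $\mathcal E$ is nonincreasing and $E(\cM(T))\le\mathcal E(T)\le E(\cG)$, we obtain \eqref{BV3}. Finally, \eqref{loc3} with $\psi=1$ gives
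$$
|M_i(t)\Delta M_i(t')|^2\le C\,E(\cG)\,(t'-t)\big(\mathcal E(t)-\mathcal E(t')\big),\qquad0<t<t' .
$$
By the Cauchy--Schwarz inequality, $t\mapsto M_i(t)$ is absolutely continuous in $L^1$. So \eqref{evol2}, which holds for a.e. $t$, can be integrated across $\Sigma$. This is \eqref{BV1}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ATW} {\sc F. Almgren, J. Taylor, L. Wang:} Curvature-driven flows: a variational approach. SIAM J. Control Optim. {\bf 31} (1993), 387--438.

\bibitem{BCK} {\sc G. Bellettini, A. Chambolle, Sh. Kholmatov:} Minimizing movements for forced anisotropic mean curvature flow of partitions with mobilities. Proc. Roy. Soc. Edinburgh Sect. A {\bf 151} (2021), 1135--1170.

\bibitem{BK} {\sc G. Bellettini, Sh. Kholmatov:} Minimizing movements for mean curvature flow of partitions. SIAM J. Math. Anal. {\bf 50} (2018), 4117--4148.

\bibitem{Br} {\sc K. Brakke:} The Motion of a Surface by its Mean Curvature. Princeton University Press, Princeton, 1978.

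\bibitem{Car} {\sc D. Caraballo:} A variational scheme for the evolution of polycrystals by curvature. Ph.D. thesis, Princeton University, 1996.

\bibitem{CLM} {\sc M. Cicalese, G. P. Leonardi, F. Maggi:} Improved convergence theorems for bubble clusters I. The planar case. Indiana Univ. Math. J. {\bf 65} (2016), 1979--2050.

\bibitem{DGS} {\sc D. De Gennaro, S. Stuvard:} The Brakke-BV structure of flat flows. arXiv:2610.15511.

\bibitem{DG} {\sc E. De Giorgi:} Movimenti di partizioni. Progr. Nonlinear Differential Equations Appl. {\bf 25} (1996), 1--4.

\bibitem{FHLS} {\sc J. Fischer, S. Hensel, T. Laux, T. Simon:} The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions. arXiv:2003.05478.

\bibitem{GP} {\sc E. Gilbert, H. Pollak:} Steiner minimal trees. SIAM J. Appl. Math. {\bf 16} (1968), 1--29.

\bibitem{GMP} {\sc M. G\"o{\ss}wein, J. Menzel, A. Pluda:} Existence and uniqueness of the motion by curvature of regular networks. Interfaces Free Bound. {\bf 25} (2023), 109--154.

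\bibitem{Hu} {\sc G. Huisken:} Asymptotic behavior for singularities of the mean curvature flow. J. Differential Geom. {\bf 31} (1990), 285--299.

\bibitem{INS} {\sc T. Ilmanen, A. Neves, F. Schulze:} On short time existence for the planar network flow. J. Differential Geom. {\bf 111} (2019), 39--89.

\bibitem{JN} {\sc V. Julin, J. Niinikoski:} Consistency of the flat flow solution to the volume preserving mean curvature flow. Arch. Ration. Mech. Anal. {\bf 248} (2024).

\bibitem{KT17} {\sc L. Kim, Y. Tonegawa:} On the mean curvature flow of grain boundaries. Ann. Inst. Fourier (Grenoble) {\bf 67} (2017), 43--142.

\bibitem{KT20} {\sc L. Kim, Y. Tonegawa:} Existence and regularity theorems of one-dimensional Brakke flows. Interfaces Free Bound. {\bf 22} (2020), 505--550.

\bibitem{LO} {\sc T. Laux, F. Otto:} Convergence of the thresholding scheme for multi-phase mean-curvature flow. Calc. Var. Partial Differential Equations {\bf 55} (2016), Art. 129.

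\bibitem{Le} {\sc J. Leray:} Sur le mouvement d'un liquide visqueux emplissant l'espace. Acta Math. {\bf 63} (1934), 193--248.

\bibitem{LS} {\sc S. Luckhaus, T. Sturzenhecker:} Implicit time discretization for the mean curvature flow equation. Calc. Var. Partial Differential Equations {\bf 3} (1995), 253--271.

\bibitem{Mag} {\sc F. Maggi:} Sets of Finite Perimeter and Geometric Variational Problems. Cambridge University Press, Cambridge, 2012.

\bibitem{MNPS} {\sc C. Mantegazza, M. Novaga, A. Pluda, F. Schulze:} Evolution of networks with multiple junctions. arXiv:1611.08254.

\bibitem{MNT} {\sc C. Mantegazza, M. Novaga, V. M. Tortorelli:} Motion by curvature of planar networks. Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf 3} (2004), 235--324.

\bibitem{Sch} {\sc R. Sch\"atzle:} Hypersurfaces with mean curvature given by an ambient Sobolev function. J. Differential Geom. {\bf 58} (2001), 371--420.

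\bibitem{ST24} {\sc S. Stuvard, Y. Tonegawa:} On the existence of canonical multi-phase Brakke flows. Adv. Calc. Var. {\bf 17} (2024), 33--78.

\bibitem{ST25} {\sc S. Stuvard, Y. Tonegawa:} The epsilon-regularity theorem for Brakke flows near triple junctions. arXiv:2510.02969.

\bibitem{TW} {\sc Y. Tonegawa, N. Wickramasekera:} The blow up method for Brakke flows: networks near triple junctions. Arch. Ration. Mech. Anal. {\bf 221} (2016), 1161--1222.

\end{thebibliography}

\end{document}
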